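\documentclass[12pt]{amsart}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fS}{\mathfrak{S}}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}

\theoremstyle{remark}
\newtheorem{rk}{Remark}

\begin{document}
\title{Finite generation of Euler rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} For bundles with fibre an arbitrary closed oriented manifold, the
Miller-Morita-Mumford classes $\pi_!(e^{i+1})$ are shown to generate a finitely generated
$\Q$-algebra, and the full tautological ring to have finite Krull dimension.
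\end{abstract}
\subjclass[2020]{55R40, 57R20, 57P10.}
\maketitle

\section*{Introduction} Let $W$ be a closed connected oriented smooth manifold of even
dimension $d>0$, and let $\pi:E\to B$ be an oriented smooth bundle with fibre $W$. Cohomology
is taken with rational coefficients. Evaluating $c\in H^*(BSO(d))$ on the vertical tangent
bundle and integrating along the fibres gives a class $\kappa_c\in H^*(B)$. For
$B=B\Diff^+(W)$, these classes generate the \emph{tautological ring} $R^*(W)$. The powers of
the Euler class $e$ give the \emph{Miller-Morita-Mumford classes}
\[\kappa_i=\pi_!(e^{i+1})\in H^{di}(B),\]
and the subalgebra $\sE(\pi)\subset H^*(B)$ which they generate is the \emph{Euler ring}
\cite{prigge}. Three facts about it are standard.

\begin{enumerate}
\item The class $\kappa_0$ is the Euler characteristic of the fibre.
\item The class $e$ depends only on the fibre homotopy type of $\pi$. It makes sense for any
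oriented fibration whose fibre satisfies Poincar\'e duality, see \cite[\S 3]{hllrw},
\cite{prigge} and \S\ref{s1}.
\item If $\pi$ is the Borel construction of a torus action on $W$, the localisation formula
gives $\kappa_i=\sum_j a_j^i$ for $i\ge 1$, where the $a_j$ are the Euler classes of the
tangent representations at the isolated fixed points.
\end{enumerate}

Mumford \cite{mumford} proved finite generation for surfaces of genus $g>1$, and Grigoriev
\cite{grigoriev} extended it to $R^*(\#^g S^n\times S^n)$ for $n$ odd and $g>1$; see also
\cite{ggrw}. Randal-Williams \cite[Th. A]{rw} proved that $R^*(W)$ is finitely generated in
two cases: when $W$ has no odd cohomology, and when $\chi(W)\ne 0$ and $W$ has no even
cohomology outside degrees $0$ and $d$. His relations also apply to the Euler ring in these
cases. In the same paper he showed that $R^*(W)$ can fail to be finitely generated. Prigge
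\cite{prigge} computed the universal Euler ring for even spheres, complex projective spaces
and some products of odd spheres.

For a general manifold, these results leave open whether the Euler ring is finitely generated
and whether $R^*(W)$ has finite Krull dimension. We prove that both are always true.

Let $X$ be a connected space whose rational cohomology is finite-dimensional and satisfies
Poincar\'e duality in even dimension $d>0$. Put
\[p=\dim H^{ev}(X),\qquad q=\dim H^{odd}(X),\qquad N=(p+1)(q+1).\]
Define $\epsilon_k\in\sE(\pi)$ by treating the $\kappa_i$ as power sums and passing to
elementary symmetric functions:
\[\sum_{k\ge 0}\epsilon_kt^k=\exp\Big(\sum_{i\ge 1}(-1)^{i-1}\kappa_i\frac{t^i}{i}\Big).\]

\begin{thm}\label{t1} Let $\pi$ be any oriented fibration with fibre $X$.
\begin{enumerate}
\item[(a)] We have $\epsilon_k=0$ for all $k\ge N$, and
\[e^2\big(e^{N-1}-\epsilon_1e^{N-2}+\dots+(-1)^{N-1}\epsilon_{N-1}\big)=0.\]
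Thus $\sE(\pi)$ is generated by $\kappa_1,\dots,\kappa_{N-1}$, and $e$ is integral over it.
\item[(b)] The class $\epsilon_k$ is nilpotent for $k>p$. Thus $\sE(\pi)/\sqrt0$ is generated
by $\kappa_1,\dots,\kappa_p$.
\item[(c)] The Krull dimension of $\sE(\pi)$ is at most $p-1$, and at most $p-2$ if $q>0$.
\end{enumerate}
\end{thm}

There is no hypothesis on the base or on the monodromy beyond orientability, so this covers
the universal smooth bundle, the universal topological bundle and the universal fibration. For
complex projective spaces, the two ranges of $k$ and the bound $p-1$ are optimal (Remark
\ref{r2}).

Finite generation being false for the full tautological ring, we prove the following
substitute.

\begin{thm}\label{t2} For every $W$ as above, $R^*(W)/\sqrt0$ is a subalgebra of a finitely
generated $\Q$-algebra, the space $\Spec R^*(W)$ is noetherian, and the Krull dimension of
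$R^*(W)$ is at most $\frac d2p^2+p$, where $p=\dim H^{ev}(W)$.
\end{thm}

We do not claim that this last bound is sharp. Odd dimensions present no difficulty in either
theorem: there $e=0$, and the remaining $\kappa_c$ have odd degree, hence square zero.

\section{The Euler class, homotopically}\label{s1}

Fix an oriented fibration $\pi:E\to B$ with fibre $X$. We write $E^k$ for its $k$-th fibre
power over $B$, and $\times$ for the external product of classes on fibre powers. Base changes
of $\pi$ are still denoted by $\pi$, and we omit $\pi^*$ from the notation.

The rational cochains of the fibres form a local system of complexes $\sA$ on $B$, that is, a
parametrised $H\Q$-module; compare \cite[\S 2]{rw} and \cite[\S 3]{hllrw}. For any $Z\to B$,
the K\"unneth formula gives
\[H^*(Z;\sA^{\otimes k})=H^*(E^k\times_BZ),\]
and fibre integration is induced by the orientation $\sA\to\Q[-d]$. The resulting pairing
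$\sA\otimes\sA\to\Q[-d]$ is perfect on each stalk, hence perfect. Its copairing is a class
$\Delta\in H^d(E^2)$, compatible with base change, such that
\[(\pr_1)_!(\Delta\cdot\pr_2^*z)=z\qquad (z\in H^*(E)).\]
The \emph{Euler class} $e\in H^d(E)$ is the restriction of $\Delta$ to the diagonal. For a
bundle of manifolds, $\Delta$ is the image of the Thom class of the fibrewise diagonal, and
$e$ is the usual class.

If $s$ is a section of $\pi$, put $\Delta_s=(s\pi,\mathrm{id})^*\Delta\in H^d(E)$. Pulling the
above identity back by $s$, we get
\begin{equation}\label{e1}
\pi_!(\Delta_s\cdot z)=s^*z.
\end{equation}

After base change to $E^k$, the fibration has tautological sections $s_1,\dots,s_k$. For
$y\in H^*(E)$ write $y_{(i)}=\pr_i^*y\in H^*(E^k)$, and set
\begin{equation}\label{e2}
\Delta_{ij}=\pi_!(\Delta_{s_i}\Delta_{s_j})=(\pr_i,\pr_j)^*\Delta\in H^d(E^k).
\end{equation}
Then $\Delta_{ij}=\Delta_{ji}$ and $\Delta_{ii}=e_{(i)}$. Computing
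$\pi_!(\Delta_{s_i}\Delta_{s_j}\Delta_{s_l})$ by \eqref{e1}, once with $s=s_i$ and once with
$s=s_j$, gives
\begin{equation}\label{e3}
\Delta_{ij}\Delta_{il}=\Delta_{ij}\Delta_{jl}\qquad\text{for all }i,j,l.
\end{equation}
Finally, for $i\ne j$, formula \eqref{e1} over $E^{k-1}$ says that the integral of
$\Delta_{ij}\cdot w$ along the $j$-th factor is the restriction of $w$ to the locus where the
$j$-th coordinate equals the $i$-th.

\section{Gram determinants}\label{s2}

Call a partition $\lambda$ \emph{large} if $\lambda_{p+1}\ge q+1$. Every $k\ge N$ has a large
partition. We denote by $\chi_\lambda$ the irreducible character of $\fS_k$ attached to a
partition $\lambda$ of $k$. The one result we need from the literature is the hook theorem
(\cite{br}, \cite[Cor. 1.9]{deligne}): if $V$ is a super vector space of dimension $p|q$ and
$\lambda$ is large, then the $\lambda$-isotypic part of $V^{\otimes k}$ is zero, $\fS_k$
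acting with the Koszul signs.

\begin{prop}\label{p1} Let $x_1,\dots,x_k,y_1,\dots,y_k\in H^{ev}(E)$, and let $G$ be the
matrix with entries $G_{ij}=\pi_!(x_iy_j)$.
\begin{enumerate}
\item[(a)] If $\lambda$ is a large partition of $k$, then
$\sum_{\sigma\in\fS_k}\chi_\lambda(\sigma)\prod_iG_{\sigma(i)i}=0$.
\item[(b)] If $k>p$, then $(\det G)^{q+1}=0$.
\end{enumerate}
\end{prop}

The use of Schur functors to produce tautological relations is due to Randal-Williams
\cite{rw}. The proof of (b) adapts Kimura's argument that a morphism between
finite-dimensional motives of opposite parities is nilpotent for the tensor product
\cite[Prop. 6.1]{kimura}.

\begin{proof} Let $\lambda$ be a large partition of some integer $n$. The group $\fS_n$ acts
on $E^n$ over $B$, hence on the Serre spectral sequence of $E^n\to B$. By the hook theorem,
the central idempotent of $\Q[\fS_n]$ attached to $\lambda$ kills $H^*(X^n)$, hence the second
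page. It therefore acts nilpotently on each $H^j(E^n)$. Being an idempotent, it acts by zero:
\begin{equation}\label{e4}
\text{the $\lambda$-isotypic part of $H^*(E^n)$ vanishes.}
\end{equation}

For (a), take $n=k$. Since the $x_i$ are even, \eqref{e4} gives
\[\sum_\sigma\chi_\lambda(\sigma)\,x_{\sigma(1)}\times\dots\times x_{\sigma(k)}=0.\]
Multiply by $y_1\times\dots\times y_k$ and integrate along all the factors.

For (b), take $n=k(q+1)$ and let $\lambda$ have $k$ parts equal to $q+1$; it is large. Let
$u_1,\dots,u_k$ be the standard basis of $\Q^k$. The linear map
\[(\Q^k)^{\otimes n}\to H^{ev}(E^n),\qquad
u_{i_1}\otimes\dots\otimes u_{i_n}\mapsto x_{i_1}\times\dots\times x_{i_n}\]
is $\fS_n$-equivariant. The group $GL_k$ acts on the tensor
\[\Big(\sum_{\sigma\in\fS_k}\sgn(\sigma)\,u_{\sigma(1)}\otimes\dots\otimes
u_{\sigma(k)}\Big)^{\otimes(q+1)}\]
through $\det^{q+1}$, which is its irreducible representation of highest weight $\lambda$. By
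Schur-Weyl duality this tensor is $\lambda$-isotypic for $\fS_n$. So \eqref{e4} gives
\[\Big(\sum_{\sigma\in\fS_k}\sgn(\sigma)\,x_{\sigma(1)}\times\dots\times
x_{\sigma(k)}\Big)^{\times(q+1)}=0.\]
Multiply by $(y_1\times\dots\times y_k)^{\times(q+1)}$ and integrate.
\end{proof}

\section{Multiples of the Euler class}\label{s3}

For $y\in H^{ev}(E)$, define $\epsilon_k(y)\in H^{ev}(B)$ by
\[\sum_{k\ge0}\epsilon_k(y)t^k=\exp\Big(\sum_{i\ge1}(-1)^{i-1}\pi_!(ey^i)\frac{t^i}{i}\Big),\]
so that $\epsilon_k=\epsilon_k(e)$. Expanding the exponential gives the familiar formula
\begin{equation}\label{e5}
k!\,\epsilon_k(y)=\sum_{\sigma\in\fS_k}\sgn(\sigma)\prod_{\gamma}\pi_!(ey^{|\gamma|}),
\end{equation}
where $\gamma$ runs through the cycles of $\sigma$ and $|\gamma|$ is the length of $\gamma$.
We shall deduce Theorem \ref{t1} from a statement about all multiples of $e$.

\begin{prop}\label{p2} Let $y\in H^{ev}(E)$. Suppose either that $k\ge N$ and $e$ divides $y$,
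or that $k>p$ and $e^q$ divides $y$. Then
\[\sum_{l=1}^k(-1)^{l-1}\epsilon_{k-l}(y)\,ey^l=0\qquad\text{and}\qquad\epsilon_k(y)=0.\]
\end{prop}

\begin{proof} We work in the commutative ring $H^{ev}(E^k)$. Put
\[D=\det(\Delta_{ij})_{1\le i,j\le k},\qquad \eta=e_{(1)}\cdots e_{(k)}.\]
By \eqref{e3}, $\Delta_{ij}$ kills the difference between the $i$-th and $j$-th rows of this
matrix. Hence $\Delta_{ij}D=0$ for $i\ne j$, and therefore
\begin{equation}\label{e6}
D\cdot\prod_i\Delta_{\sigma(i)i}=
\begin{cases}\eta D&\text{if }\sigma=1,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

By \eqref{e2}, the matrix $(\Delta_{ij})$ is of the type considered in Proposition \ref{p1},
for the base change of $\pi$ to $E^k$. If $k\ge N$, choose a large partition $\lambda$ of $k$
and multiply the relation of Proposition \ref{p1} (a) by $D$. By \eqref{e6} we get
$\chi_\lambda(1)\eta D=0$, so $\eta D=0$. If $k>p$, note that \eqref{e6} gives $D^2=\eta D$,
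so that $\eta^qD=D^{q+1}=0$ by Proposition \ref{p1} (b). Under either hypothesis, we have
obtained
\begin{equation}\label{e7}
\sum_{\sigma\in\fS_k}\sgn(\sigma)\prod_iy_{(i)}\Delta_{\sigma(i)i}
=y_{(1)}\cdots y_{(k)}D=0.
\end{equation}

Integrate \eqref{e7} along the factors $2,\dots,k$. A cycle of $\sigma$ on the indices
$i_1,\dots,i_l$ contributes the factor
\[y_{(i_1)}\cdots y_{(i_l)}\,\Delta_{i_1i_2}\Delta_{i_2i_3}\cdots\Delta_{i_li_1}.\]
By the last sentence of \S\ref{s1}, integrating successively along $i_l,\dots,i_2$ turns it
into $(ey^l)_{(i_1)}$. So the cycle containing $1$ leaves $ey^l$, where $l$ is its length, and
every other cycle $\gamma$ leaves $\pi_!(ey^{|\gamma|})$. There are $(k-1)!/(k-l)!$ cycles of
length $l$ containing $1$, each of sign $(-1)^{l-1}$. By \eqref{e5}, the permutations of the
remaining indices contribute $(k-l)!\,\epsilon_{k-l}(y)$. Dividing by $(k-1)!$, we get the
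first relation.

Applying $\pi_!$ to it and using Newton's identity gives $k\,\epsilon_k(y)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}] The relations in (a) are the case $y=e$ of
Proposition \ref{p2}. They show that every $\kappa_i$ is a polynomial in
$\epsilon_1,\dots,\epsilon_{N-1}$, hence in $\kappa_1,\dots,\kappa_{N-1}$.

Let $\fp$ be a prime ideal of $\sE(\pi)$, and let $K$ be an algebraic closure of its residue
field. By (a), the series $\sum\epsilon_kt^k$ is a polynomial. Over $K$ we may write it as
$\prod_{j=1}^\rho(1+a_jt)$ with all $a_j\ne0$, and then
\[\kappa_i=a_1^i+\dots+a_\rho^i\quad\text{in }K\qquad(i\ge1).\]
The classes $\epsilon_k(e^{q+1})$ belong to $\sE(\pi)$, and their images in $K$ are the
elementary symmetric functions of the $a_j^{q+1}$. In particular $\epsilon_\rho(e^{q+1})\ne0$,
so $\rho\le p$ by the second case of Proposition \ref{p2}. Thus $\epsilon_k$ lies in every
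prime ideal for $k>p$, which proves (b).

For (c), it suffices to bound the transcendence degree $\tau$ of $K$ over $\Q$. Let
$b_1,\dots,b_m$ be the distinct values among the $a_j$, with multiplicities $n_1,\dots,n_m$.
Then $\tau$ is the transcendence degree of $\Q(b_1,\dots,b_m)$. Consider the linear form
$\phi:K[T]\to K$ sending $T^i$ to the image of $\pi_!(e^i)$. Since $\pi_!(1)=0$ and
$\pi_!(e)=p-q$, we have
\[\phi(f)=\sum_{j=1}^m\frac{n_j}{b_j}f(b_j)+\alpha f(0)+\beta f'(0),\]
where $\alpha=-\sum n_j/b_j$ and $\beta=p-q-\rho$. By the Chinese remainder theorem, the
bilinear form $\phi(fg)$ has rank $m+2$ if $\beta\ne0$, and rank $m+1$ if $\beta=0$ and
$\alpha\ne0$. Its rank is at most $p$ by Proposition \ref{p1} (b).

If $\beta\ne0$, then $\tau\le m\le p-2$. If $\beta=0$ and $q>0$, then
$\tau\le\rho=p-q\le p-2$, because $q$ is even by Poincar\'e duality. There remains the case
$\beta=q=0$, where $1\le m\le\rho=p$. Either $\alpha\ne0$ and $m\le p-1$, or $\alpha=0$ is a
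nontrivial algebraic relation among the $b_j$. In both events $\tau\le p-1$.
\end{proof}

\begin{rk}\label{r1} The class $e$ is the handle element of the commutative Frobenius algebra
$\sA$. Over a field, the link between the handle element and semisimplicity goes back to
Abrams \cite{abrams}, and linear forms of the above shape occur in the study of
two-dimensional topological field theories \cite{kok}. Proposition \ref{p2} gives exact
relations over the ring $H^{ev}(B)$, which need be neither reduced nor noetherian.
\end{rk}

\begin{rk}\label{r2} Let the $n$-torus act on $\C\P^n$ with weights $t_0=0,t_1,\dots,t_n$, so
that $p=n+1$, $q=0$ and $N=p+1$. The fixed points have Euler classes
$a_j=\prod_{i\ne j}(t_i-t_j)$, so $\epsilon_p=a_0\cdots a_n$ is not nilpotent. For the
lexicographic order with $t_n>\dots>t_1$ and for $j\ge1$, the leading monomial of $a_j$ is
$t_j^jt_{j+1}\cdots t_n$. Hence $a_1,\dots,a_n$ are algebraically independent. As they are
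integral over $\sE(\pi)$, this ring has dimension $n=p-1$, in agreement with \cite{prigge}.

At the other extreme, if $p=2$ and $q>0$, Theorem \ref{t1} says that $\sE(\pi)$ is a
finite-dimensional vector space. For surfaces, the $\kappa_i$ satisfy no relation in a range
of degrees growing with the genus \cite{miller,morita}. So the number of generators in (a)
cannot be bounded in terms of $p$ alone.
\end{rk}

\section{The full tautological ring}\label{s4}

The algebra $H^*(BSO(d))$ has $d/2$ generators, all of even degree. Theorem \ref{t2} is
therefore the case $r=d/2$ of the next result.

\begin{prop}\label{p3} Let $x_1,\dots,x_r\in H^{ev}(E)$, and let $R\subset H^{ev}(B)$ be the
subalgebra generated by the fibre integrals of all monomials in the $x_i$. Then $R/\sqrt0$
embeds in a finitely generated $\Q$-algebra, the space $\Spec R$ is noetherian, and
$\dim R\le rp^2+p$.
\end{prop}

\begin{proof} For a monomial $c$ in $T_1,\dots,T_r$, put $\phi(c)=\pi_!(c(x_1,\dots,x_r))$.
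Let $H$ be the infinite matrix $(\phi(ab))$ indexed by pairs of monomials. Call a set $S$ of
monomials \emph{admissible} if it has at most $p$ elements, all of degree $<p$, and either is
empty or contains $1$. There are finitely many such sets. For each of them, let $G_S$ be the
submatrix of $H$ indexed by $S\times S$, let $J_S\subset R$ be the radical of the ideal
generated by the minors of $H$ of size $|S|+1$, and put
\[R_S=(R/J_S)[1/\det G_S].\]
This ring is reduced, and $\Spec R_S$ is a locally closed subspace of $\Spec R$.

We claim that these subspaces cover $\Spec R$. Let $\fp$ be a prime ideal with residue field
$K$, and extend $\phi$ to a linear form on $K[T_1,\dots,T_r]$. The kernel of the bilinear form
$\phi(fg)$ is an ideal; let $Q$ be the quotient algebra. Its dimension is the rank of $H$ over
$K$, which is at most $p$ by Proposition \ref{p1} (b). The subspaces of $Q$ spanned by the
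monomials of degree $\le j$ increase strictly with $j$ until they fill $Q$. So $Q$ has an
admissible basis $S$, and then $\fp\in\Spec R_S$.

Next we show that $R_S$ is finitely generated. If $S$ is empty, it is a quotient of $\Q$.
Otherwise, consider the following matrices over $R_S$:
\[M_i=G_S^{-1}\cdot\big(\phi(T_iab)\big)_{a,b\in S}\qquad(1\le i\le r).\]
Let $v$ be the row vector $(\phi(a))_{a\in S}$, and let $u$ be the standard column vector
indexed by $1\in S$. At any point of $\Spec R_S$, the set $S$ is a basis of the corresponding
algebra $Q$, and $M_i$ is the matrix of multiplication by $T_i$ in this basis. Hence
\[\phi(T_1^{k_1}\cdots T_r^{k_r})=v\,M_1^{k_1}\cdots M_r^{k_r}\,u\]
at every point, and so in $R_S$, since $R_S$ is reduced. It follows that $R_S$ is obtained by
inverting one element in the algebra generated by the entries of $v$ and of the $M_i$. There
are at most $rp^2+p$ such entries.

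Thus $R/\sqrt0$ embeds in the finitely generated algebra $\prod_SR_S$, and $\Spec R$ is a
finite union of noetherian subspaces, hence noetherian. Moreover, every residue field of $R$
has transcendence degree at most $rp^2+p$ over $\Q$. The Krull dimension of a domain containing
$\Q$ is at most its transcendence degree, and the bound on $\dim R$ follows.
\end{proof}

\end{document}
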